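\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{mathtools}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\E{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\N{\mathbb{N}}
\newcommand\T{\mathbb{T}}
\newcommand\D{\mathbb{D}}
\newcommand\eps{\varepsilon}
\newcommand\cP{\mathcal{P}}
\newcommand\cF{\mathcal{F}}
\newcommand\Conj{\mathcal{C}}
\newcommand\Bx{\mathtt{Box}}
\newcommand\Cor{\mathtt{Cor}}
\newcommand\Def{\mathtt{Def}}
\newcommand\Err{\mathtt{Err}}
\newcommand\dist{\operatorname{dist}}
\newcommand\re{\operatorname{Re}}

\begin{document}

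\baselineskip=17pt

\title{An inverse theory for $k$-wise correlations in product spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cP$ be a distribution on a product of $k$ finite alphabets. The inverse problem for $k$-wise correlations asks for a description of the bounded functions $f_1,\ldots,f_k$ whose product has a large mean under a high tensor power of $\cP$. Bhangale, Khot, Liu, and Minzer solved it for pairwise connected distributions when $k=3$. We prove a local inverse theorem for all pairwise connected distributions and all $k$: after a random restriction which leaves a constant fraction of the coordinates free, each $f_j$ correlates with a nilsequence of degree $k-2$ and bounded complexity. The degree is optimal, and nilsequences cannot be replaced by polynomial phases of any bounded degree. The proof establishes a dichotomy between structure and randomness relative to a factor of a limit system, and it gives no bound on the complexity or on the fraction of free coordinates.
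\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

\subsection{Motivation}

Let $\Sigma_1,\ldots,\Sigma_k$ be finite sets with at least two elements, and let $\cP$ be a probability distribution on $\Sigma_1\times\cdots\times\Sigma_k$ whose marginals $\cP_j$ have full support. Write $\D$ for the closed unit disc. The \emph{$k$-wise correlation} of functions $f_j:\Sigma_j^n\to\D$ is
\begin{equation}\label{eq-corr}
\E_{(z_1,\ldots,z_k)\sim\cP^{\otimes n}}\, f_1(z_1)\cdots f_k(z_k).
\end{equation}
The inverse problem is to describe $f_1$ when \eqref{eq-corr} stays away from zero as $n$ grows. It is the analytic question behind the programme of Bhangale, Khot, and Minzer on satisfiable constraint satisfaction problems, and it is posed as Question 2.6 in Minzer's survey \cite{minzer}. Special cases have led to the bounds in \cite{bklm-dhj} for the density Hales--Jewett theorem on three letters.

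Call a pair $(i,j)$ \emph{connected} if the support of the marginal of $\cP$ on $\Sigma_i\times\Sigma_j$ is a connected bipartite graph, and call $\cP$ \emph{pairwise connected} if this holds whenever $i\neq j$. Some hypothesis of this kind is needed, since otherwise random functions have large correlation (Remark \ref{rem-connected}). Under a much stronger connectivity assumption, Mossel \cite{mossel} showed that $f_1$ correlates with a function of low degree. Bhangale, Khot, Liu, and Minzer \cite{bklm7} reached the same conclusion for all $\cP$ without abelian embeddings. For $k=3$ and every pairwise connected $\cP$, they proved in \cite{bklm6}, extending \cite{bkm4}, that random restrictions of $f_1$ correlate with product functions $\prod_i g_i(x_i)$. This is their \emph{local} inverse theorem. They deduced from it a \emph{global} one, in which $f_1$ correlates with a product function times a function of low degree.

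For $k\geq4$, product functions no longer suffice, because the averages \eqref{eq-corr} include the counts of $k$-term progressions in $\mathbb{F}_q^n$. That case belongs to the inverse theory of the Gowers norms \cite{tz,gtz,cs-inverse,cgs}, which relies on a group structure. A general $\cP$ has none. To our knowledge, no inverse theorem covering all pairwise connected distributions was known for any $k\geq4$. We prove the local inverse theorem for every $k$.

\subsection{Main results}

We first describe the structured functions. A \emph{nilmanifold of degree at most $s$} is a quotient $X=N/\Lambda$ of a connected Lie group $N$ by a discrete subgroup, together with closed connected subgroups $N=N_0=N_1\supset N_2\supset\cdots$ such that $N_{s+1}=\{1\}$, $[N_i,N_j]\subset N_{i+j}$, and $\Lambda\cap N_i$ is cocompact in $N_i$. We fix a compatible metric $d_X$ on each such $X$.

Let $\Sigma$ be a set of size $q\geq2$ and let $I$ be a finite set. A map $g:\Sigma^I\to N$ is \emph{polynomial} if it is a finite pointwise product of maps, each of which depends on a set $S\subset I$ of coordinates only and takes values in $N_{|S|}$. A \emph{type} of degree at most $s$ is a pair $(X,F)$ with $X$ as above and $F:X\to\D$ Lipschitz. The \emph{nilsequences} of this type are the functions $x\mapsto F(g(x)\Lambda)$ with $g$ polynomial. For a finite family $\cF$ of types, put
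\[
\|f\|_{\cF}\coloneqq\sup_{(X,F)\in\cF,\ g}\big|\E_{x\in\Sigma^I}f(x)\overline{F(g(x)\Lambda)}\big|.
\]
The circle $\T=\R/\Z$ with $N_s=\R$ gives the \emph{polynomial phases} $e(P)\coloneqq e^{2\pi\mathrm{i}P}$. Here $P:\Sigma^I\to\T$ is a \emph{polynomial of degree at most $s$}, that is, a sum of functions of at most $s$ coordinates. For $s=1$ these are the unimodular product functions.

Let $\sigma$ be a distribution on $\Sigma$ and $0<p\leq q\min_a\sigma(a)$. A \emph{$(\sigma,p)$-restriction} $\rho$ treats the coordinates of $\Sigma^n$ independently. It leaves a coordinate free with probability $p$, and freezes it to the value $a$ with probability $\sigma(a)-p/q$. Filling the free coordinates uniformly thus produces a sample from $\sigma^{\otimes n}$. We write $f_\rho$ for the resulting function of the free coordinates, and
\[
\Cor^\sigma_{p,\cF}(f)\coloneqq\E_\rho\|f_\rho\|_\cF.
\]
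We drop $\sigma$ from the notation when it is uniform.

\begin{theorem}[Inverse theorem for $k$-wise correlations]\label{thm-main}
Let $k\geq3$, and suppose that the pairs $(1,j)$, $2\leq j\leq k$, are connected for $\cP$. For every $\eta>0$ there are $p>0$ and a finite family $\cF$ of types of degree at most $k-2$ such that for all $n$ and all $f_j:\Sigma_j^n\to\D$,
\[
\big|\E_{\cP^{\otimes n}}f_1(z_1)\cdots f_k(z_k)\big|^{2^{k-1}}\leq\Cor^{\cP_1}_{p,\cF}(f_1)+\eta.
\]
\end{theorem}

In particular, suppose that \eqref{eq-corr} has modulus at least $\delta$, and put $\delta'=\delta^{2^{k-1}}/4$. Then $\|(f_1)_\rho\|_\cF\geq\delta'$ with probability at least $\delta'$, where $p$ and $\cF$ depend on $\cP$ and $\delta$ only. For $k=3$ this is the qualitative content of the local theorem in \cite{bklm6}. A concrete new case is that of the progressions $z,z+d,\ldots,z+(k-1)d$ with $z\in\mathbb{F}_q^n$ and $d\in\{0,1\}^n$, for primes $q\geq k\geq4$.

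Theorem \ref{thm-main} is deduced from a statement about one function. For $t\in[0,1]^m$ with $|t|\coloneqq\sum_jt_j\leq1$, a \emph{$t$-cube} in $\Sigma^I$ is the following random map $x:\{0,1\}^m\to\Sigma^I$. Independently for each $i\in I$, choose a label $\ell(i)\in\{0,\ldots,m\}$ with $\PP(\ell(i)=j)=t_j$ for $j\geq1$, and choose independently a uniform pair $(x_i^0,x_i^1)$ of distinct letters. With the convention $\omega_0=0$, set
\[
x(\omega)_i\coloneqq x_i^{\omega_{\ell(i)}}.
\]
Edges in different directions thus change disjoint sets of coordinates. Writing $\Conj$ for complex conjugation, we define
\[
\Bx^m_\eps(f)\coloneqq\E\prod_{\omega\in\{0,1\}^m}\Conj^{|\omega|}f(x(\omega)),\qquad x\text{ an }(\eps,\ldots,\eps)\text{-cube}.
\]

\begin{theorem}[Dichotomy in product spaces]\label{thm-dichotomy}
Fix $\Sigma$ of size $q\geq2$ and $s\geq0$, and put $m=s+1$.
\begin{itemize}
\item[(i)] For all $0<\eps\leq 1/(2m)$ and $\eta>0$ there are $p>0$ and a finite family $\cF$ of types of degree at most $s$ such that for all $n$ and $f:\Sigma^n\to\D$,
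\[
\Bx^m_\eps(f)\leq\Cor_{p,\cF}(f)+\eta.
\]
\item[(ii)] For every finite family $\cF$ of types of degree at most $s$ and every $\eta>0$ there is $C$ such that for all $n$, $f:\Sigma^n\to\D$, and $0<p\leq1$,
\[
\Cor_{p,\cF}(f)\leq C\,\Bx^m_{p(1-1/q)/m}(f)^{1/2^m}+\eta.
\]
\end{itemize}
\end{theorem}

We prove Theorem \ref{thm-dichotomy}(ii) in Section \ref{sec-obstructions}, where we also show that the degree $k-2$ in Theorem \ref{thm-main} cannot be lowered. The case $k=3$ and the case of finite fields both suggest that polynomial phases, perhaps multiplied by functions of low degree, should account for all large correlations. Proposition \ref{prop-heisenberg} shows that they do not. Theorem \ref{thm-dichotomy}(i) and Theorem \ref{thm-main} are proved in Section \ref{sec-dichotomy}.

In two respects we obtain less than is known for $k=3$. Our proof gives no bounds on $p$ or $\cF$, and we do not prove a global version in which the nilsequence is the same for all restrictions.

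\subsection{Technical innovations}

Our method has parallels in Jamneshan's uncountable Furstenberg--Zimmer theory \cite{jamneshan}, although we use no theorem of that paper directly. There, a system is specified by an algebra of observables with a state, and a space of points is recovered afterwards. A structure theorem relative to a factor is then viewed as an ordinary structure theorem carried out over the factor, and choices which vary over the factor are glued along countable partitions instead of being made by measurable selection. Table \ref{tab-dictionary} lists analogous notions in product spaces.

\begin{table}[ht]
\begin{tabular}{|c|c|}
\hline
\textbf{Measure-preserving systems} & \textbf{Product spaces}\\
\hline\hline
Group elements & Swaps of blocks of coordinates\\
\hline
Alaoglu--Birkhoff projection & Weak limit of swaps of small blocks\\
\hline
Invariant factor & Stable factor\\
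\hline
Conditioning on the factor & Random restriction\\
\hline
Countable concatenation & Choice of a type for each restriction\\
\hline
\end{tabular}
\medskip
\caption{Analogues of the notions used in Sections \ref{sec-limit} and \ref{sec-dichotomy}.}\label{tab-dictionary}
\end{table}

The first difficulty is that resampling a fraction of the coordinates is not an idempotent operation, so the cubes above lack the basic properties of the Host--Kra cube measures \cite{hk}. In Section \ref{sec-limit}, we let first $n\to\infty$ and then $t\to0$. A monotonicity argument shows that the second limit exists as a state, however the ratios of the $t_j$ behave. The limit has a factor consisting of the events which are insensitive to small noise, and relative to this factor it is a cubic coupling in the sense of Candela and Szegedy \cite{cs-couplings}. Their theorem then supplies a nilspace, which is a tower of compact abelian extensions. Randomly sampled translates are used here as in the correspondence principle of Tao and Ziegler \cite{tz}, and idempotent weak limits as in the work of Furstenberg and Katznelson \cite{fk}.

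The second difficulty is to return to exact nilsequences on $\Sigma^I$. In Section \ref{sec-stability}, we show that a map into a nilmanifold which sends most cubes close to cubes is close to a polynomial map, uniformly in $I$. The induction follows a scheme from low-degree testing \cite{bkssz}, with the random identification of variables introduced by Bafna, Srinivasan, and Sudan \cite{bss}; see also \cite{ass}. Those works test exact identities, whereas we must also allow a small error at every point.

\section{Preliminaries}\label{sec-prelim}

Throughout, $\Sigma$ has size $q\geq2$, and $\Sigma^I$ carries the uniform measure unless another one is named. For a set $A$, we write $A^{[m]}$ for the set of maps $\{0,1\}^m\to A$.

\subsection{Random cubes}

Every function on $\Sigma^I$ has an orthogonal Efron--Stein decomposition $G=\sum_{S\subset I}G_S$, where $G_S$ depends on the coordinates in $S$ only \cite[Chapter 8]{odonnell}. Replacing a letter by a uniformly chosen different letter multiplies functions of mean zero on $\Sigma$ by $-1/(q-1)$. Hence a one-dimensional $t$-cube satisfies
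\begin{equation}\label{eq-noise}
\E\, G(x(0))\overline{G(x(1))}=\sum_{S}\Big(1-\frac{qt}{q-1}\Big)^{|S|}\|G_S\|_2^2.
\end{equation}
We will use \emph{small set expansion}, a consequence of hypercontractivity \cite[Chapter 10]{odonnell}. For each $\vartheta<1$ there is $c=c(q,\vartheta)>0$ such that, whenever $|1-qt/(q-1)|\leq\vartheta$,
\begin{equation}\label{eq-sse}
\PP(x(0)\in B,\ x(1)\in B)\leq\PP(B)^{1+c}\qquad\text{for all }B\subset\Sigma^I.
\end{equation}

A \emph{cube morphism} is a map $\varphi:\{0,1\}^m\to\{0,1\}^{m'}$ each of whose components is of the form $0$, $1$, $\omega_j$, or $1-\omega_j$.

\begin{lemma}\label{lem-cubes}
Let $x$ be a $t$-cube in $\Sigma^I$.
\begin{itemize}
\item[(i)] If $\varphi$ is a cube morphism into the domain of $x$, then $x\circ\varphi$ is a $t'$-cube, where $t'_j$ is the sum of the $t_l$ over the components $l$ of $\varphi$ which depend on $\omega_j$.
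\item[(ii)] Let $x'$ and $x''$ be the restrictions of $x$ to the faces $\omega_j=0$ and $\omega_j=1$, and let $G$ be any complex function of such a face. In the region $|t|\leq1/2$, the quantity $\E\,G(x')\overline{G(x'')}$ is non-negative and non-increasing in $t_j$.
\end{itemize}
\end{lemma}

\begin{proof}
Assertion (i) holds because the law of $(x_i^0,x_i^1)$ is symmetric. For (ii), condition on the set of coordinates with label outside $\{0,j\}$, together with their labels and pairs. The law of these data does not depend on $t_j$. On the other coordinates, $(x',x'')$ is a one-dimensional cube with parameter $t_j/(1-\sum_{l\neq j}t_l)\leq1/2$. Now apply \eqref{eq-noise}.
\end{proof}

In particular, $\Bx_\eps^m(f)$ is non-increasing in $\eps\in(0,1/(2m)]$. The quantity $\Cor_{p,\cF}(f)$ is non-increasing in $p$ by the triangle inequality, since freezing coordinates of a nilsequence leaves a nilsequence of the same type.

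We also recall the box inequality, which follows from $m$ applications of the Cauchy--Schwarz inequality. Let $w=(w_1,\ldots,w_m)$ have independent components, let $w^0,w^1$ be independent copies of $w$, and let $b_j$ be a $\D$-valued function of $w$ which does not depend on $w_j$. Then
\begin{equation}\label{eq-box}
\Big|\E\, f(w)\prod_{j=1}^mb_j(w)\Big|^{2^m}\leq\E\prod_{\omega\in\{0,1\}^m}\Conj^{|\omega|}f(w_1^{\omega_1},\ldots,w_m^{\omega_m}).
\end{equation}

\subsection{Cubes in nilmanifolds}\label{sec-nil}

Let $X=N/\Lambda$ have degree at most $s$. The group $C^m(N)\leq N^{[m]}$ is generated by the maps which equal a fixed element of $N_j$ on a face of codimension $j$ and equal $1$ elsewhere. Its image $C^m(X)\subset X^{[m]}$ is compact, and an element of $C^{s+1}(X)$ is determined by its values at the vertices $\omega\neq0$. For $s\geq1$, the torus $Z=N_s/(N_s\cap\Lambda)$ acts freely on $X$, and the quotient $N/N_s\Lambda$ has degree at most $s-1$. For $c\in C^{s+1}(X)$ and $z\in Z^{[s+1]}$,
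\begin{equation}\label{eq-vertical}
z\cdot c\in C^{s+1}(X)\quad\text{if and only if}\quad\sum_\omega(-1)^{|\omega|}z(\omega)=0.
\end{equation}
These facts can be found in \cite{candela1,candela2,hk-book}.

A polynomial $g:\Sigma^I\to N$ sends every realization $x$ of a $t$-cube into $C^m(N)$. Indeed, a factor of $g$ which depends on $S$ gives an $N_{|S|}$-valued function of at most $|S|$ of the $\omega_j$. Such a function is a product of generators supported on faces of codimension at most $|S|$.

\subsection{Cubic couplings}

\begin{definition}[{\cite[Definition 3.1]{cs-couplings}}]\label{def-coupling}
A \emph{cubic coupling} on a standard Borel space $\Omega$ is a sequence of probability measures $\mu^{[m]}$ on $\Omega^{[m]}$, $m\geq0$, with the following properties. We write $\mu=\mu^{[0]}$.
\begin{itemize}
\item[(i)] (Consistency) For every injective cube morphism $\varphi:\{0,1\}^m\to\{0,1\}^{m'}$, the map $c\mapsto c\circ\varphi$ sends $\mu^{[m']}$ to $\mu^{[m]}$.
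\item[(ii)] (Ergodicity) $\mu^{[1]}=\mu\times\mu$.
\item[(iii)] (Conditional independence) If two faces of codimension one intersect, then the restrictions of $c\sim\mu^{[m]}$ to them are conditionally independent given the restriction to their intersection.
\end{itemize}
For bounded $u$, put $\|u\|_{U^m}^{2^m}\coloneqq\int\prod_\omega\Conj^{|\omega|}u(c(\omega))\,d\mu^{[m]}(c)$.
\end{definition}

We quote three results about compact nilspaces. These are compact metrizable spaces $W$ with distinguished sets of cubes $C^m(W)\subset W^{[m]}$, and their morphisms send cubes to cubes. The nilspace axioms will not be needed.

\begin{theorem}\label{thm-quoted}
Let $s\geq0$.
\begin{itemize}
\item[(a)] \cite[Theorem 4.2]{cs-couplings} For every cubic coupling on $\Omega$ there are a compact $s$-step nilspace $W$ and a Borel map $\chi:\Omega\to W$ such that $\chi\circ c\in C^m(W)$ for $\mu^{[m]}$-almost every $c$ and all $m$, and $\|u\|_{U^{s+1}}=\|\E(u|\chi)\|_{U^{s+1}}$ for all bounded $u$.
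\item[(b)] \cite{camarena}, \cite[Theorems 2.6.1 and 2.7.3]{candela2} Every compact $s$-step nilspace is an inverse limit of compact $s$-step nilspaces of finite rank. Up to isomorphism, there are countably many of the latter.
\item[(c)] \cite{cgs} Every compact $s$-step nilspace of finite rank admits a continuous injective morphism into a nilmanifold of degree at most $s$ in the sense of Section \ref{sec-intro}.
\end{itemize}
\end{theorem}

They enter only through the following consequence.

\begin{corollary}\label{cor-absolute}
There is a countable family $\cF_\infty$ of types of degree at most $s$ with the following property. Given a cubic coupling on $\Omega$, a Borel function $u:\Omega\to\D$, and $\eta>0$, there are $(X,F)\in\cF_\infty$ and a Borel map $\phi:\Omega\to X$ such that $\phi\circ c\in C^m(X)$ for $\mu^{[m]}$-almost every $c$ and all $m$, and
\[
\re\int u\cdot\overline{F\circ\phi}\,d\mu>\|u\|_{U^{s+1}}^{2^{s+1}}-\eta.
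\]
\end{corollary}

\begin{proof}
Fix an embedding as in (c) for each nilspace of finite rank. Pair each of the countably many targets $X$ with a countable set of Lipschitz functions which is dense in $C(X,\D)$. This defines $\cF_\infty$.

By (a), $\|u\|_{U^{s+1}}^{2^{s+1}}\leq\|\E(u|\chi)\|_{L^1}$. The right-hand side is the supremum of $\re\int u\cdot\overline{H\circ\chi}\,d\mu$ over continuous $H:W\to\D$. By (b) and the Stone--Weierstrass theorem, we may restrict to those $H$ which factor through a nilspace of finite rank. Embed this nilspace, extend $H$ by Tietze's theorem, and approximate the extension uniformly.
\end{proof}

\section{Approximate polynomials}\label{sec-stability}

This section is finitary. A \emph{test cube} of dimension $m$ is a $t$-cube whose parameter $t$ is first drawn uniformly from the simplex $\{t\in[0,1]^m:|t|\leq1\}$. For $m=0$ it is a uniform point. If $X$ has degree at most $s$, the \emph{defect} of a map $\phi:\Sigma^I\to X$ is
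\[
\Def(\phi)\coloneqq\sum_{m=1}^{s+1}\E\,\dist\big(\phi\circ x_m,C^m(X)\big),
\]
where $x_m$ is a test cube of dimension $m$ and $X^{[m]}$ has the maximum metric. Our goal is

\begin{theorem}[Stability]\label{thm-stability}
For every $X=N/\Lambda$ and $\kappa>0$ there is $\theta=\theta(q,X,\kappa)>0$ with the following property. For every finite $I$ and every $\phi:\Sigma^I\to X$ with $\Def(\phi)\leq\theta$, there is a polynomial $g:\Sigma^I\to N$ such that $\E_x\,d_X(\phi(x),g(x)\Lambda)\leq\kappa$.
\end{theorem}

Most of the work concerns the circle. Fix $m\geq1$. For $P:\Sigma^n\to\T$, let $\|P\|\coloneqq(\E\|P(x)\|_\T^2)^{1/2}$, where $\|\cdot\|_\T$ is the distance to the nearest integer. Let $d(P)$ be the corresponding distance from $P$ to the compact group of polynomials of degree less than $m$. For a test cube $x$ of dimension $m$, put
\[
\Err(P)\coloneqq\E\Big\|\sum_\omega(-1)^{|\omega|}P(x(\omega))\Big\|_\T^2.
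\]

Write $B_j=\ell^{-1}(j)$ and $n_j=|B_j|$. By Dirichlet's integral, a labelling $\ell$ occurs in the test cube with probability $m!\,n_0!\cdots n_m!/(n+m)!$. Thus $(n_0,\ldots,n_m)$ is uniform among the tuples of non-negative integers with sum $n$. In particular, all $m+1$ labels are used with probability tending to $1$ as $n\to\infty$. A star, as in $\PP^*$, $\E^*$, and $\Err^*$, indicates conditioning on this event.

We begin with maps which are already fairly close to a polynomial.

\begin{lemma}\label{lem-near}
There are $c,d_0>0$ and $n_*$, depending only on $q$ and $m$, such that $\Err^*(P)\geq c\,d(P)^2$ whenever $n\geq n_*$ and $d(P)\leq d_0$.
\end{lemma}

\begin{proof}
Subtracting a polynomial of degree less than $m$ changes neither side, so we may assume that $\|P\|=d(P)\eqqcolon d$. Lift $P$ to $R:\Sigma^n\to[-1/2,1/2]$, so that $\|R\|_2=d$. As $\sum_{|S|<m}R_S$ is a polynomial of degree less than $m$ modulo $1$, we have $\sum_{|S|\geq m}\|R_S\|_2^2\geq d^2$.

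Let $D=\sum_\omega(-1)^{|\omega|}R(x(\omega))\in\R$. Expanding the square for a fixed labelling gives
\[
\E(D^2|\ell)=2^m\sum_S\|R_S\|_2^2\prod_{j=1}^m\Big(1-\Big(\frac{-1}{q-1}\Big)^{|S\cap B_j|}\Big).
\]
Each factor in the product is non-negative, and it is at least $1$ when $|S\cap B_j|$ is odd. If $|S|=a\geq m$, then $|S\cap B_1|,\ldots,|S\cap B_m|$ are all odd with probability
\[
\binom{\lfloor(a-m)/2\rfloor+m}{m}\Big/\binom{a+m}{m}.
\]
This is positive and tends to $2^{-m}$ as $a\to\infty$, so it is at least some $2c_1>0$ depending only on $m$. Choose $n_*$ such that for $n\geq n_*$ some label is unused with probability at most $\min(c_1,1/2)$. Then $\E^*D^2\geq c_1d^2$ and $\PP^*\leq2\PP$.

It remains to compare $|D|$ with $\|D\|_\T$. The set $B=\{|R|>2^{-m-2}\}$ has measure at most $4^{m+2}d^2$. If at most one vertex of $x$ lies in $B$, then $|D|\leq3/4$, and so $\|D\|_\T\geq|D|/3$. Since always $|D|\leq2^m$, we obtain
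\begin{equation}\label{eq-near}
9\,\Err^*(P)\geq c_1d^2-2\cdot4^m\sum_{\omega\neq\omega'}\PP(x(\omega)\in B,\ x(\omega')\in B).
\end{equation}
Given $t$, the pair $(x(\omega),x(\omega'))$ is a $t'$-cube, where $t'$ is a non-empty sum of the $t_j$. Almost surely $|1-qt'/(q-1)|<1$. For any $\vartheta<1$, \eqref{eq-sse} bounds each probability in \eqref{eq-near} by
\[
\PP(B)^{1+c(q,\vartheta)}+\PP\big(|1-qt'/(q-1)|>\vartheta\big)\,\PP(B).
\]
Taking first $\vartheta$ close to $1$ and then $d_0$ small makes the subtracted term in \eqref{eq-near} at most $c_1d^2/2$.
\end{proof}

Maps which are far from all polynomials are handled by lowering the dimension. For distinct coordinates $i,j$ and a permutation $\pi$ of $\Sigma$, we call $H=\{x:x_j=\pi(x_i)\}$ a \emph{hyperplane over $\{i,j\}$}. Deleting either of the two coordinates identifies $H$ with $\Sigma^{n-1}$. The numbers $d(P|_H)$ and $\Err^*(P|_H)$ do not depend on which one is deleted.

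\begin{lemma}\label{lem-average}
Let $n\geq m+2$. If the pair $\{i,j\}$ and the permutation $\pi$ are chosen uniformly, then $\Err^*(P)=\E_H\,\Err^*(P|_H)$.
\end{lemma}

\begin{proof}
View a starred test cube in $H$ as a cube in $\Sigma^n$ with $\ell(j)=\ell(i)$. Because $\pi$ is uniform, the pair $(\pi(x_i^0),\pi(x_i^1))$ is a uniform pair of distinct letters, independent of the other data. A labelling of all $n$ coordinates which uses every label arises with probability proportional to
\[
\sum_{l=0}^m\binom{n_l}{2}\frac{n_0!\cdots n_m!}{n_l}=\frac{n-m-1}{2}\,n_0!\cdots n_m!.
\]
We have therefore sampled a starred test cube in $\Sigma^n$.
\end{proof}

\begin{lemma}\label{lem-glue}
For every $d_0>0$ there are $K$ and $\kappa_0>0$, depending only on $q$ and $d_0$, with the following property. If more than $K$ pairs $\{i,j\}$ carry a hyperplane $H$ with $d(P|_H)\leq\kappa_0$, then $d(P)\leq d_0$.
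\end{lemma}

\begin{proof}
Choose $r$ with $(1-1/q)^{r/2}\leq d_0/2$, and let $K=2r^2$. A graph with more than $K$ edges contains a matching or a star with $r$ edges. In both cases we find hyperplanes
\[
H_a=\{x:x_{j_a}=\pi_a(x_{i_a})\},\qquad d(P|_{H_a})\leq\kappa_0,\qquad 1\leq a\leq r,
\]
where $j_1,\ldots,j_r$ are distinct and none of them occurs among $i_1,\ldots,i_r$.

Let $E_a$ be the operator on $\T$-valued functions which substitutes $\pi_a(x_{i_a})$ for $x_{j_a}$. These additive operators commute, preserve the polynomials of degree less than $m$, and increase $\|\cdot\|$ by a factor of at most $\sqrt q$. By hypothesis, $d(E_aP)\leq\kappa_0$. We have
\[
P=\sum_{a=1}^r(1-E_1)\cdots(1-E_{a-1})E_aP+(1-E_1)\cdots(1-E_r)P.
\]
The last term vanishes on each $H_a$. The $H_a$ are independent events of probability $1/q$, so
\[
d(P)\leq r(1+\sqrt q)^r\kappa_0+(1-1/q)^{r/2}.
\]
This is at most $d_0$ for small $\kappa_0$.
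\end{proof}

\begin{proposition}\label{prop-circle}
For every $\kappa>0$ there is $\theta=\theta(q,m,\kappa)>0$ such that $\Err(P)\geq\theta$ for all $n$ and all $P:\Sigma^n\to\T$ with $d(P)\geq\kappa$.
\end{proposition}

\begin{proof}
First fix $n$. If $\Err(P)=0$, or if $n>m$ and $\Err^*(P)=0$, then all $m$-fold differences of $P$ in distinct coordinates vanish. Letting $J_i$ substitute a fixed letter for $x_i$, we see from
\[
P=\sum_S\prod_{i\in S}(1-J_i)\prod_{i\notin S}J_iP
\]
that $P$ has degree less than $m$. By compactness, the proposition holds for each fixed $n$, and for $n>m$ the number
\[
\theta_n\coloneqq\inf\big(\{1\}\cup\{\Err^*(P): P:\Sigma^n\to\T,\ d(P)\geq\kappa\}\big)
\]
is positive.

Take the constants from Lemmas \ref{lem-near} and \ref{lem-glue}. We may assume that $\kappa\leq\kappa_0$. Let $n$ be large and $d(P)\geq\kappa$. If $d(P)\leq d_0$, then $\Err^*(P)\geq c\kappa^2$. Otherwise $d(P|_H)\geq\kappa$ for all hyperplanes over all but $K$ pairs. By Lemma \ref{lem-average},
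\[
\theta_n\geq\min\Big(c\kappa^2,\ \Big(1-K\big/\tbinom n2\Big)\theta_{n-1}\Big)
\]
for all large $n$. Since $\sum_n1/\binom n2$ converges, $\theta_n$ is bounded away from zero. Finally, $\Err\geq\Err^*/2$ for $n\geq n_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-stability}]
Consider a sequence of maps $\phi:\Sigma^I\to X$, with varying $I$, along which $\Def(\phi)\to0$. It suffices to find polynomials $g$ with $d_X(\phi,g\Lambda)\to0$ in probability. We induct on $s$. For $s=0$, the space $X$ is a point.

Let $s\geq1$, and let $Z$ be the torus from Section \ref{sec-nil}. The projections of the maps $\phi$ to $N/N_s\Lambda$ have defect tending to zero, so they are approximated by polynomials into $N/N_s$. Lifting these factor by factor gives polynomials $g$ into $N$. Choose $P(x)\in Z$ so that $P(x)\cdot g(x)\Lambda$ is closest to $\phi(x)$. By compactness of $X$,
\[
d_X(\phi,P\cdot g\Lambda)\to0\quad\text{in probability}.
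\]

Let $x$ be a test cube of dimension $s+1$. Its vertices are uniform, so the distance from $(P\cdot g\Lambda)\circ x$ to $C^{s+1}(X)$ tends to zero in probability. On the other hand, $(g\Lambda)\circ x$ lies in $C^{s+1}(X)$. By \eqref{eq-vertical} and compactness of $Z^{[s+1]}\times C^{s+1}(X)$, the sum $\sum_\omega(-1)^{|\omega|}P(x(\omega))$ tends to zero in probability. Apply Proposition \ref{prop-circle} to each component of $P$. It approximates $P$ by a sum of $Z$-valued functions of at most $s$ coordinates. Lift each of these functions to $N_s$, and multiply $g$ by the lifts.
\end{proof}

We will use the theorem in the form of a linear inequality, which can be averaged.

\begin{corollary}\label{cor-penalty}
For every type $(X,F)$ and $\eta>0$ there is $K(X,F,\eta)>0$ such that for all finite $I$, all $f:\Sigma^I\to\D$, and all $\phi:\Sigma^I\to X$,
\[
\|f\|_{\{(X,F)\}}\geq\re\E\,f\cdot\overline{F\circ\phi}-K(X,F,\eta)\,\Def(\phi)-\eta.
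\]
\end{corollary}

\begin{proof}
Take $\theta$ from Theorem \ref{thm-stability}, with $\kappa$ so small that its product with the Lipschitz constant of $F$ is at most $\eta$. Put $K(X,F,\eta)=1/\theta$. If $\Def(\phi)\leq\theta$, the theorem applies. Otherwise the right-hand side is negative.
\end{proof}

\section{The limit system and its stable factor}\label{sec-limit}

In this section, we fix functions $f_\alpha:\Sigma^{n_\alpha}\to\D$, $\alpha\in\N$, and attach to them a system which is a cubic coupling relative to a factor. The symbol $\lim_\alpha$ denotes the limit along a fixed non-principal ultrafilter.

Let $\Gamma=\bigoplus_{b\geq1}\Z/2\Z$, with basis $e_1,e_2,\ldots$, and let $\Gamma_r=\{0,1\}^r$ be the span of $e_1,\ldots,e_r$. Put $\Omega=\D^\Gamma$, and let $u:\Omega\to\D$ be evaluation at $0$. A continuous map on $\Omega^{[m]}$ is \emph{local} if for some $r$, called a \emph{depth}, it depends only on the entries indexed by $\Gamma_r$ at each vertex. The local functions form a dense subalgebra of $C(\Omega^{[m]})$.

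Set $\eps_b=2^{-b-2}$. Let $\Phi$ be a local function on $\Omega^{[m]}$ of depth $r$, and let $t\in[0,1]^m$ with $|t|\leq1/4$. Take an $(\eps_1,\ldots,\eps_r,t)$-cube $x$ in $\Sigma^{n_\alpha}$, and define
\begin{equation}\label{eq-state}
\lambda_t^\alpha(\Phi)\coloneqq\E\,\Phi(c),\qquad c(\omega)_\gamma\coloneqq f_\alpha(x(\gamma,\omega))\quad(\gamma\in\Gamma_r,\ \omega\in\{0,1\}^m).
\end{equation}
By Lemma \ref{lem-cubes}(i), this does not depend on the choice of the depth. A point of $\Omega$ thus records the value of $f_\alpha$ at a word, together with its values after some auxiliary blocks of letters have been swapped.

We say that functions $\psi^\alpha(t)$ \emph{tend to $L$ at small scales} if for every $\eta>0$ there is $\tau>0$ such that
\[
\lim_\alpha\sup_{t\in[\tau',\tau]^m}|\psi^\alpha(t)-L|\leq\eta\qquad\text{for all }0<\tau'\leq\tau.
\]

\begin{theorem}\label{thm-limit}
There are Borel probability measures $\mu^{[m]}$ on $\Omega^{[m]}$, $m\geq0$, and a measure-preserving Borel map $\pi$ from $(\Omega,\mu^{[0]})$ to a standard probability space $(Y,\nu)$, with the following properties.
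\begin{itemize}
\item[(i)] For local $\Phi$, the functions $\lambda_t^\alpha(\Phi)$ tend to $\int\Phi\,d\mu^{[m]}$ at small scales.
\item[(ii)] For $\mu^{[m]}$-almost every $c$, the point $\pi(c(\omega))$ does not depend on $\omega$.
\item[(iii)] Let $\mu^{[m]}=\int\mu_y^{[m]}\,d\nu(y)$ be the disintegration over this point. Then $(\mu_y^{[m]})_{m\geq0}$ is a cubic coupling for almost every $y$.
\end{itemize}
\end{theorem}

We call $Y$ the \emph{stable factor}. The proof is divided into two lemmas.

\begin{lemma}\label{lem-existence}
There are measures $\mu^{[m]}$ satisfying Theorem \ref{thm-limit}(i). They are consistent in the sense of Definition \ref{def-coupling}(i).
\end{lemma}

\begin{proof}
Suppose that the functions $\psi^\alpha$ are real, uniformly bounded, and non-increasing in each variable. On $[\tau',\tau]^m$ they lie between $\psi^\alpha(\tau,\ldots,\tau)$ and $\psi^\alpha(\tau',\ldots,\tau')$. They therefore tend to $\sup_{\tau>0}\lim_\alpha\psi^\alpha(\tau,\ldots,\tau)$ at small scales.

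Now let $\Phi(c)=\prod_\omega\Phi_\omega(c(\omega))$ with real local functions $\Phi_\omega$ on $\Omega$. For a tuple $A=(A_1,\ldots,A_m)$ of non-empty subsets of $\{0,1\}$, put
\[
\psi_A^\alpha(t)\coloneqq\sum_{a_1^0,a_1^1\in A_1}\cdots\sum_{a_m^0,a_m^1\in A_m}\E\prod_{\omega}\Phi_{(a_1^{\omega_1},\ldots,a_m^{\omega_m})}(c(\omega)),
\]
with $c$ as in \eqref{eq-state}. Fix $j$ and the indices $a_l^0,a_l^1$ for $l\neq j$. The sum over $a_j^0,a_j^1$ then factors as in Lemma \ref{lem-cubes}(ii), with the same real function $G$ on both faces. So $\psi_A^\alpha$ is non-increasing in each $t_j$.

In the sum $\sum_A(-1)^{\#\{j:|A_j|=1\}}\psi_A^\alpha(t)$, only the $2^m$ terms with $a_j^0\neq a_j^1$ for all $j$ survive. Each of them equals $\lambda_t^\alpha(\Phi)$, since the law of $c$ is invariant under reflections. Hence $\lambda_t^\alpha(\Phi)$ has a limit at small scales.

By linearity and uniform approximation, the same holds for all local $\Phi$. The limit is a positive unital functional, and the Riesz representation theorem gives $\mu^{[m]}$. Consistency follows from Lemma \ref{lem-cubes}(i): for an injective morphism, the parameter $t'$ has small positive entries whenever $t$ does.
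\end{proof}

Let $T_b$ be the translation by $e_b$ on $\Omega=\D^\Gamma$, acting at all vertices of $\Omega^{[m]}$ simultaneously. It preserves $\mu^{[m]}$ by Lemma \ref{lem-cubes}(i), and we use the same letter for the induced unitary operator. View $\mu^{[m+1]}$ as a coupling of two copies of $\mu^{[m]}$, and define the Markov operator $Q_m$ on $L^2(\mu^{[m]})$ by
\[
\int\Phi_0\cdot Q_m\Phi_1\,d\mu^{[m]}=\int\Phi_0\otimes\Phi_1\,d\mu^{[m+1]}.
\]
Similarly, write a point of $\Omega^{[m+2]}$ as $(c_{00},c_{10},c_{01},c_{11})$ with entries in $\Omega^{[m]}$.

\begin{lemma}\label{lem-projection}
We have $T_b\to Q_m$ in the weak operator topology as $b\to\infty$. For local functions $\Phi_0,\Phi_1,\Phi_2$ on $\Omega^{[m]}$,
\begin{equation}\label{eq-three}
\int\Phi_0(c_{00})\Phi_1(c_{10})\Phi_2(c_{01})\,d\mu^{[m+2]}=\int\Phi_0\cdot Q_m\Phi_1\cdot Q_m\Phi_2\,d\mu^{[m]}.
\end{equation}
Moreover, $Q_m$ is a conditional expectation.
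\end{lemma}

\begin{proof}
Let $\Psi$ be the integrand on the left-hand side of \eqref{eq-three}, and let $r$ be a depth for it. For $r<b<b'$ and small $t$, Lemma \ref{lem-cubes}(i) gives
\[
\lambda^\alpha_t(\Phi_0\cdot T_b\Phi_1\cdot T_{b'}\Phi_2)=\lambda^\alpha_{(t,\eps_b,\eps_{b'})}(\Psi).
\]
Take the limit in $\alpha$, and then let $t\to0$. Convergence at small scales imposes no condition on the ratios of the parameters. Therefore
\begin{equation}\label{eq-double}
\int\Phi_0\cdot T_b\Phi_1\cdot T_{b'}\Phi_2\,d\mu^{[m]}\to\int\Psi\,d\mu^{[m+2]}
\end{equation}
as $b\to\infty$, uniformly in $b'>b$. With $\Phi_2=1$, consistency and density give $T_b\to Q_m$ weakly. Letting first $b'\to\infty$ and then $b\to\infty$ in \eqref{eq-double} now proves \eqref{eq-three}.

By consistency, $(c_{10},c_{01})$ has law $\mu^{[m+1]}$. Taking $\Phi_0=1$ in \eqref{eq-three} thus gives $Q_m=Q_m^*Q_m$. So $Q_m$ is both a Markov operator and an orthogonal projection, and hence a conditional expectation \cite[Chapter 13]{efhn}.
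\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-limit}]
Assertion (i) is Lemma \ref{lem-existence}. Choose $\pi:\Omega\to Y$ with $Q_0=\E(\cdot|\pi)$. Then $\mu^{[1]}=\int\mu_y^{[0]}\times\mu_y^{[0]}\,d\nu(y)$ is the relatively independent product over $Y$. By consistency, any two distinct vertices of $c\sim\mu^{[m]}$ have law $\mu^{[1]}$. This proves (ii) and the ergodicity required in (iii).

There are countably many cube morphisms, so consistency passes to almost every $y$ by (ii) and uniqueness of disintegration. Finally, let $c\mapsto\kappa_c$ be a probability kernel representing $Q_m$. By \eqref{eq-three}, the law of $(c_{00},c_{10},c_{01})$ under $\mu^{[m+2]}$ is
\[
\int\delta_c\times\kappa_c\times\kappa_c\,d\mu^{[m]}(c).
\]
Since $y$ is a function of $c_{00}$, the same formula relates $\mu_y^{[m+2]}$ to $\mu_y^{[m]}$ for almost every $y$. Hence the faces $(c_{00},c_{10})$ and $(c_{00},c_{01})$ are conditionally independent given $c_{00}$ under $\mu_y^{[m+2]}$. Any other pair of distinct intersecting faces of codimension one is the image of this pair under a symmetry of the cube.
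\end{proof}

\begin{remark}
The stable factor need not be trivial. If $f_\alpha$ is the majority function on $2\alpha+1$ bits, then small noise rarely changes its value, and $u$ is a non-constant function on $Y$. This is why the analysis has to be relative to $Y$.
\end{remark}

\section{Nilsequences as obstructions}\label{sec-obstructions}

In this section, we prove the converse half of the dichotomy and use it to examine the hypothesis and the conclusion of Theorem \ref{thm-main}.

\begin{proof}[Proof of Theorem \ref{thm-dichotomy}(ii)]
Let $(X,F)\in\cF$. The vertices $\omega\neq0$ separate the points of $C^m(X)$. By the Stone--Weierstrass theorem, there are continuous $F_{l,\omega}:X\to\D$ with
\[
\Big|\overline{F(c(0))}-\sum_{l=1}^C\prod_{\omega\neq0}F_{l,\omega}(c(\omega))\Big|\leq\eta\qquad\text{for all }c\in C^m(X),
\]
where $C$ depends only on $\cF$ and $\eta$.

Fix a restriction $\rho$ and a partition $I_1,\ldots,I_m$ of its set $I$ of free coordinates. Let $w^0,w^1\in\Sigma^I$ be independent and uniform, and let $x(\omega)$ agree with $w^{\omega_j}$ on $I_j$. For a polynomial $g$, apply the approximation to $c=(g\Lambda)\circ x$. When $w^1$ is fixed, each factor $F_{l,\omega}(c(\omega))$ is independent of one of the blocks of $w^0$. By \eqref{eq-box},
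\[
\|f_\rho\|_\cF\leq\eta+C\Big(\E\prod_\omega\Conj^{|\omega|}f_\rho(x(\omega))\Big)^{1/2^m}.
\]
Average over $\rho$ and over a uniformly random partition, and use Jensen's inequality. A coordinate belongs to $I_j$ and has $w_i^0\neq w_i^1$ with probability $p(1-1/q)/m$, which gives the claim.
\end{proof}

\begin{remark}\label{rem-connected}
The hypothesis of Theorem \ref{thm-main} is necessary. If $(1,j)$ is not connected, there are surjections $\chi_1:\Sigma_1\to\{0,1\}$ and $\chi_j:\Sigma_j\to\{0,1\}$ which agree on the support of $\cP$. Apply them coordinatewise, and compose with a uniformly random function $\{0,1\}^n\to\{\pm1\}$ to define $f_1$ and $f_j$. With the other functions equal to $1$, the correlation is $1$. For fixed $m,\eps,p$, the vertices of a cube inside a random restriction have distinct images under $\chi_1$ with probability $1-o(1)$. So the expectation of $\Bx^m_\eps((f_1)_\rho)$ tends to zero. By Theorem \ref{thm-dichotomy}(ii), so does that of $\|(f_1)_\rho\|_\cF$ for every fixed $\cF$.
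\end{remark}

\begin{remark}
The degree $s=k-2$ in Theorem \ref{thm-main} is optimal. Let $q\geq k$ be prime, and let $\cP$ be the law of $(z,z+d,\ldots,z+(k-1)d)$ for uniform $z,d\in\mathbb{F}_q$. Let $P$ be the sum of $\lfloor n/s\rfloor$ monomials $x_{i_1}\cdots x_{i_s}$ in disjoint sets of $s$ variables. The functions $f_j=e\big((-1)^{j-1}\binom{k-1}{j-1}P/q\big)$ have correlation $1$. For $0<\eps<1/s$, the alternating sum of one monomial over an $s$-dimensional cube is not almost surely constant. Hence $\Bx^s_\eps(f_1)=\vartheta^{\lfloor n/s\rfloor}$ with $|\vartheta|<1$. Theorem \ref{thm-dichotomy}(ii) then excludes all types of degree at most $s-1$.
\end{remark}

The next example shows that non-abelian nilmanifolds are needed. It combines the observation of Furstenberg and Weiss \cite{fw} about Heisenberg nilsystems with the symmetrization argument of Alon and Beigel \cite{ab}. Note that $\Bx^3_{1/6}$ for $q=2$ is an $8$-wise correlation. Its distribution on $\{0,1\}^8$ is pairwise connected, since all two-dimensional marginals have full support.

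\begin{proposition}\label{prop-heisenberg}
There are $f_n:\{0,1\}^n\to\D$ with $\liminf_n\Bx^3_{1/6}(f_n)>0$ such that for every $D$ and every $0<p\leq1$,
\begin{equation}\label{eq-nophase}
\lim_{n\to\infty}\E_\rho\sup_{\deg P\leq D}\big|\E\,(f_n)_\rho\,e(P)\big|=0,
\end{equation}
where $\rho$ leaves each coordinate free with probability $p$. Moreover, $\E f_n\,L\,e(P)\to0$ uniformly over all $P$ of degree at most $D$ and all complex $L$ of Efron--Stein degree at most $D$ with $\|L\|_2\leq1$.
\end{proposition}

\begin{proof}
Let $X=N/\Lambda$ be the Heisenberg nilmanifold, and let $a\in N$ project to $(\sqrt2,\sqrt3)$ in the horizontal torus. Let $F:X\to\D$ be smooth and non-zero, with mean zero on each orbit of the centre. Translation by $a$ is uniquely ergodic, and its eigenfunctions factor through the horizontal torus \cite{hk-book}. So $F$ has a continuous spectral measure. Put $\psi(h)=F(a^h\Lambda)$ and $f_n(x)=\psi(|x|)$, where $|x|=\sum_ix_i$. This is a nilsequence of type $(X,F)$, with $g(x)=\prod_ia^{x_i}$.

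The law of $|x|$ is unimodal with atoms of size $O(n^{-1/2})$. It is therefore a mixture of uniform distributions on intervals whose lengths tend to infinity in probability. By unique ergodicity, $\E|f_n|^2\to\int|F|^2>0$. Theorem \ref{thm-dichotomy}(ii) with $p=1$ gives the first assertion.

We claim that, uniformly in $h_0\in\Z$ and in real polynomials $R$ of degree at most $D$,
\begin{equation}\label{eq-ww}
\E_{1\leq h\leq M}\,\psi(h_0+h)e(R(h))\to0\qquad(M\to\infty).
\end{equation}
For linear $R$, van der Corput's inequality and unique ergodicity bound the upper limit of the squared supremum by $\E_{h,h'\leq H}|\langle F\circ a^h,F\circ a^{h'}\rangle|$ for every $H$. This tends to zero as $H\to\infty$ by Wiener's lemma.

For general $R$, suppose that the average has modulus at least $\delta$, and let implied constants depend on $\delta$ and $D$. Apply the quantitative equidistribution theorem \cite[Theorem 2.9]{gt} to the orbit $(a^{h_0+h}\Lambda,R(h))$ in $X\times\T$. It gives a non-zero $l\in\Z^3$ with $|l|=O(1)$ such that
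\[
(l_1\sqrt2+l_2\sqrt3)h+l_3R(h)\equiv\sum_j\beta_j\binom hj\pmod 1,\qquad\beta_j=O(M^{-j}).
\]
For large $M$ this forces $l_3\neq0$. Then $e(R(h))$ is the product of a linear phase, a function of bounded period, and a function with increments $O(1/M)$. Expand the periodic function in characters and sum by parts. The linear case then shows that $M$ is bounded, which proves \eqref{eq-ww}.

Next, fix $M$ and $\eta>0$. We claim that for large $n$ and any $P$ of degree at most $D$, there is a partition of $\{0,1\}^n$ into subcubes of dimension $M$, on each of which $P$ is uniformly within $\eta$ of $R(|x|)$ for some real polynomial $R$ of degree at most $D$. This is clear for $D=0$. In general, write $P=\sum_{|S|\leq D}\beta_S\prod_{i\in S}x_i$. Ramsey's theorem gives a set $J$ of any prescribed size such that the $\beta_S$ with $S\subset J$ and $|S|=D$ are all as close as we wish to one number $\beta$. On every subcube with free set $J$, the function $P$ is then within $\eta/2$ of the sum of $\beta\binom{|x_J|}{D}$ and a polynomial of lower degree. Induction on $D$ proves the claim.

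On each subcube of any restriction, $f_n$ has the form $\psi(h_0+|x|)$. Thus \eqref{eq-ww} and the claim imply \eqref{eq-nophase}, because the number of free coordinates tends to infinity in probability. For the last assertion, put $G=f_ne(P)$ and $p=1/2$. Then
\[
\E_\rho|\E\,G_\rho|^2=\sum_S2^{-|S|}\|G_S\|_2^2\geq2^{-D}|\E\,GL|^2.\qedhere
\]
\end{proof}

\section{Dichotomy}\label{sec-dichotomy}

We now combine Sections \ref{sec-stability} and \ref{sec-limit}. Corollary \ref{cor-absolute} is applied over the stable factor, and the resulting choices are concatenated along a countable partition of $Y$. A random restriction with few free coordinates almost determines the cell of this partition, and this lets us return to the finite problem.

\begin{proof}[Proof of Theorem \ref{thm-dichotomy}(i)]
Exhaust the family $\cF_\infty$ of Corollary \ref{cor-absolute} by finite families $\cF_1\subset\cF_2\subset\cdots$. If the assertion fails, there are $\eta>0$ and functions $f_\alpha:\Sigma^{n_\alpha}\to\D$ with
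\[
\Bx^{s+1}_\eps(f_\alpha)>\Cor_{1/\alpha,\cF_\alpha}(f_\alpha)+4\eta.
\]
Put $\beta=\lim_\alpha\Bx^{s+1}_\eps(f_\alpha)$. By monotonicity of $\Cor$,
\begin{equation}\label{eq-contra}
\lim_\alpha\Cor_{p,\cF}(f_\alpha)\leq\beta-4\eta\qquad\text{for all }p>0\text{ and all finite }\cF\subset\cF_\infty.
\end{equation}
Form the limit system of Theorem \ref{thm-limit}. Let $\beta(y)\in[0,1]$ be the value of $\|u\|_{U^{s+1}}^{2^{s+1}}$ in the cubic coupling $(\mu_y^{[m]})_m$. By monotonicity of $\Bx$,
\[
\int\beta(y)\,d\nu(y)=\lim_{\tau\to0}\lim_\alpha\Bx^{s+1}_\tau(f_\alpha)\geq\beta.
\]

\emph{Step 1: concatenation over the stable factor.}
A \emph{candidate} is a triple $(X,F,\phi)$, where $(X,F)\in\cF_\infty$ and $\phi$ belongs to a fixed countable, uniformly dense set of local maps $\Omega\to X$. Enumerate the candidates as $(X_a,F_a,\phi_a)$, $a\in\N$. Define local functions $W_{a,m}$ on $\Omega^{[m]}$ by
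\begin{align*}
W_{a,0}&\coloneqq\re\big(u\cdot\overline{F_a\circ\phi_a}\big),\\
W_{a,m}(c)&\coloneqq-K(X_a,F_a,\eta)\dist\big(\phi_a\circ c,C^m(X_a)\big)\qquad(1\leq m\leq s+1),
\end{align*}
with the constants of Corollary \ref{cor-penalty}. Put
\[
S_a(y)\coloneqq\sum_{m=0}^{s+1}\int W_{a,m}\,d\mu_y^{[m]}.
\]

We claim that for almost every $y$ there is $a$ with $S_a(y)>\beta(y)-\eta$. Corollary \ref{cor-absolute} gives a type $(X,F)$ and a Borel map $\phi$ for which the corresponding sum exceeds $\beta(y)-\eta$, the terms with $m\geq1$ being zero. All marginals of $\mu_y^{[m]}$ equal $\mu_y^{[0]}$, so it suffices to approximate $\phi$ by local maps in $\mu_y^{[0]}$-measure. First approximate it by a Borel map with finitely many values. Since $X$ is path connected, such a map is the composition of a Borel function $\Omega\to[0,1]$ with a path in $X$. Approximating that function by local functions proves the claim.

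Let $E_a$ be the set of $y$ for which $a$ is the least index with $S_a(y)>\beta(y)-\eta$. These sets form a measurable partition of $Y$ up to a null set. Choose $A$ with $\nu(E_1\cup\cdots\cup E_A)\geq1-\eta$. Then
\begin{equation}\label{eq-concat}
\sum_{a\leq A}\int_{E_a}S_a\,d\nu\geq\beta-2\eta.
\end{equation}
Let $\cF=\{(X_a,F_a):a\leq A\}$ and $B=\max_{a\leq A}\sum_m\|W_{a,m}\|_\infty$.

\emph{Step 2: passage to restrictions.}
Let $h_1,\ldots,h_A$ be any non-negative local functions on $\Omega$ with $\sum_ah_a\leq1$. Let $r$ be a common depth for the $h_a$ and $\phi_a$ with $a\leq A$. Fix $\alpha$ and $0<p\leq1/4$.

Independently for each coordinate of $\Sigma^{n_\alpha}$, declare it free with probability $p$, give it the label $b\in\{1,\ldots,r\}$ with probability $\eps_b$, and give it the label $0$ otherwise. Let $I$ be the set of free coordinates. Choosing uniform pairs of distinct letters outside $I$ gives a cube $z:\Gamma_r\to\Sigma^{I^c}$. For $v\in\Sigma^I$, put
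\[
\Xi(v)\coloneqq\big(f_\alpha(v,z(\gamma))\big)_{\gamma\in\Gamma_r}.
\]
Local maps of depth $r$ can be evaluated at $\Xi(v)$. The pair $\rho=(I,z(0))$ is a restriction with parameter $p$ for the uniform measure, and $u\circ\Xi=(f_\alpha)_\rho$. If $v$ is instead a $t$-cube in $\Sigma^I$, then $z$ and $v$ together form an $(\eps_1,\ldots,\eps_r,pt)$-cube. Hence
\begin{equation}\label{eq-law}
\E_\Xi\E_v\,\Phi(\Xi\circ v)=\lambda^\alpha_{pt}(\Phi)\qquad\text{for all }\Phi\text{ of depth }r.
\end{equation}

Let $v_m$ be a test cube of dimension $m$ in $\Sigma^I$. Corollary \ref{cor-penalty}, applied to $\phi_a\circ\Xi$, gives
\[
\|(f_\alpha)_\rho\|_\cF+\eta\geq\sum_{m=0}^{s+1}\E_{v_m}W_{a,m}(\Xi\circ v_m)\qquad(a\leq A).
\]
Multiply by $\bar h_a\coloneqq\E_{v\in\Sigma^I}h_a(\Xi(v))$, sum over $a$, and average over $\Xi$. As $\sum_a\bar h_a\leq1$, the left-hand side becomes at most $\Cor_{p,\cF}(f_\alpha)+\eta$.

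On the right-hand side, we replace $\bar h_a$ by $h_a(\Xi(v_m(0)))$. Define
\[
V_{a,m}(c)\coloneqq h_a(c(0))W_{a,m}(c),\qquad\Delta_a(c)\coloneqq|h_a(c(0))-h_a(c(1))|
\]
on $\Omega^{[m]}$ and $\Omega^{[1]}$ respectively. Two independent uniform points of $\Sigma^I$ form a $(1-1/q)$-cube, so \eqref{eq-law} yields
\[
\E_\Xi\E_{v\in\Sigma^I}|h_a(\Xi(v))-\bar h_a|\leq\lambda^\alpha_{p(1-1/q)}(\Delta_a).
\]
Using \eqref{eq-law} once more, we arrive at
\begin{equation}\label{eq-finite}
\Cor_{p,\cF}(f_\alpha)+\eta\geq\sum_{a\leq A}\Big(\sum_{m=0}^{s+1}\E_t\,\lambda^\alpha_{pt}(V_{a,m})-B\lambda^\alpha_{p(1-1/q)}(\Delta_a)\Big),
\end{equation}
where $t$ is uniform in the simplex of dimension $m$.

\emph{Step 3: the limits.}
In \eqref{eq-finite}, take the limit in $\alpha$ and then let $p\to0$. Theorem \ref{thm-limit}(i) applies to the averages over $t$, because the convergence is uniform on each $[\tau',\tau]^m$ and, for fixed $p$, the probability that $\min_jpt_j<\tau'$ tends to zero with $\tau'$. In view of \eqref{eq-contra}, we obtain
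\begin{equation}\label{eq-final}
\beta-3\eta\geq\sum_{a\leq A}\Big(\sum_{m=0}^{s+1}\int V_{a,m}\,d\mu^{[m]}-B\int\Delta_a\,d\mu^{[1]}\Big).
\end{equation}
The sets $E_a$ are disjoint, so we can let $h_a\to1_{E_a}\circ\pi$ in $L^1(\mu^{[0]})$ while keeping $h_a\geq0$ and $\sum_ah_a\leq1$. By Theorem \ref{thm-limit}(ii), the integrals of the $\Delta_a$ then tend to zero. The right-hand side of \eqref{eq-final} thus tends to the left-hand side of \eqref{eq-concat}. We conclude that $\beta-3\eta\geq\beta-2\eta$, a contradiction.
\end{proof}

It remains to bound a $k$-wise correlation by a cube average. This is the only place where connectivity is used.

\begin{lemma}\label{lem-control}
Suppose that the pairs $(1,j)$, $2\leq j\leq k$, are connected for $\cP$, and put $m=k-1$. There is $p_0>0$ such that for all $n$ and all $f_j:\Sigma_j^n\to\D$,
\[
\big|\E_{\cP^{\otimes n}}f_1(z_1)\cdots f_k(z_k)\big|^{2^m}\leq\E_\rho\,\Bx^m_{1/(2m)}\big((f_1)_\rho\big),
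\]
where $\rho$ is a $(\cP_1,p_0)$-restriction.
\end{lemma}

\begin{proof}
Let $\Sigma=\Sigma_1$. For $2\leq j\leq k$, let $\kappa_j$ be the law on $\Sigma^2$ of two copies of the first letter of a sample from $\cP$ which are conditionally independent given the $j$th letter. As a matrix, $\kappa_j$ is positive semidefinite. Let $\kappa$ be the law which gives $(a,a)$ with probability $\cP_1(a)-p_0/q$ for each $a$, and which with the remaining probability $p_0$ gives a one-dimensional $(1/2)$-cube in $\Sigma$.

Each $\kappa'\in\{\kappa,\kappa_2,\ldots,\kappa_k\}$ is symmetric with marginals $\cP_1$, so
\[
\sum_{a,b}\kappa'(a,b)G(a)\overline{G(b)}=\E_{\cP_1}|G|^2-\frac12\sum_{a,b}\kappa'(a,b)|G(a)-G(b)|^2.
\]
For $\kappa'=\kappa_j$, the last sum vanishes only for constant $G$, by connectivity. For $\kappa'=\kappa$, it is $p_0$ times a fixed form which vanishes on the constants. Hence $0\leq\kappa_j\leq\kappa$ as quadratic forms when $p_0$ is small. These inequalities pass to all tensor powers.

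Fix a partition $I_2,\ldots,I_k$ of the $n$ coordinates. Take a sample from $\cP^{\otimes n}$, and condition on the restriction of $z_j$ to $I_j$ for every $j\geq2$. The parts of the sample on $I_2,\ldots,I_k$ remain independent, and $f_j(z_j)$ no longer depends on the part on $I_j$. By \eqref{eq-box} and Jensen's inequality,
\begin{equation}\label{eq-control}
\big|\E f_1(z_1)\cdots f_k(z_k)\big|^{2^m}\leq\E\prod_{\omega=(\omega_2,\ldots,\omega_k)}\Conj^{|\omega|}f_1(w_2^{\omega_2},\ldots,w_k^{\omega_k}),
\end{equation}
where the pairs $(w_j^0,w_j^1)\sim\kappa_j^{\otimes I_j}$ are independent.

When all pairs except the $j$th are fixed, the right-hand side of \eqref{eq-control} is a value of the quadratic form $\kappa_j^{\otimes I_j}$. We may therefore replace $\kappa_2,\ldots,\kappa_k$ by $\kappa$, one at a time, without decreasing it. Now average over a uniformly random partition. The coordinates are frozen as in a $(\cP_1,p_0)$-restriction, and each free coordinate changes along each of the $m$ directions with probability $1/(2m)$. The average is thus the right-hand side of the lemma.
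\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Apply Theorem \ref{thm-dichotomy}(i) with $\Sigma=\Sigma_1$, $s=k-2$, and $\eps=1/(2k-2)$ to obtain $p_1$ and $\cF$. With $p_0$ and $\rho$ as in Lemma \ref{lem-control},
\[
\big|\E_{\cP^{\otimes n}}f_1(z_1)\cdots f_k(z_k)\big|^{2^{k-1}}\leq\E_\rho\,\Cor_{p_1,\cF}\big((f_1)_\rho\big)+\eta.
\]
After both restrictions, a coordinate is free with probability $p=p_0p_1$, and it is frozen to $a$ with probability
\[
\cP_1(a)-\frac{p_0}{q}+\frac{p_0(1-p_1)}{q}=\cP_1(a)-\frac pq.
\]
The expectation on the right-hand side is therefore $\Cor^{\cP_1}_{p,\cF}(f_1)$.
\end{proof}

\end{document}
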